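\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\lk}{\mathrm{lk}}
\newcommand{\df}{\mathrm{def}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\rk}{\mathrm{rank}\,}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\eps}{\varepsilon}

\title{Near Coverings of High Dimensional Expanders --\\ stability for any number of sheets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Dinur and Meshulam proved that a $t$-sheeted near cover of a cosystolic expander is close to a genuine cover, with a stability constant of order $1/t$. We obtain a constant independent of $t$ for every three-dimensional colored complex whose links are sufficiently good spectral and coboundary expanders. Distance is counted sheet by sheet and a few sheets may be added; neither provision can be dropped. The same holds for nearly flat unitary bundles of any rank.

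As an example, we treat all Bruhat--Tits buildings of dimension at least three, apart from finitely many pairs of a type and a residue field. Their color-preserving cocompact lattices are flexibly stable, both in permutations and in the Hilbert--Schmidt norm. This completes a program of Chapman--Lubotzky and Gohla--Thom, and shows that the $p$-adic Deligne extensions, for large $p$, are neither sofic nor hyperlinear.
\end{abstract}

\section{Introduction}

A covering space is specified by gluing data, and these data can be checked one triangle at a time. The same is true of a flat vector bundle. A stability theorem says that data which pass most of the checks are close to data which pass all of them. In this paper we prove such a theorem with a constant that does not depend on the size of the fiber.

\paragraph{Near covers with many sheets.}
Place $t$ points over each vertex of a complex $X$, and a perfect matching over each edge. The result is a \emph{near cover}. Its \emph{deficiency} is the probability that a random triangle, lifted from a random point, fails to close up. Dinur and Meshulam \cite{DM} measure its distance from a genuine cover by the weight of the edges of $X$ whose matching must be changed. If $c$ is the least ratio of deficiency to distance, their main theorem gives
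\[
\tfrac2t\, h_1(X;\Sym(t))\le c\le h_1(X;\Sym(t)),
\]
where $h_1$ is the cosystolic expansion. Dikstein and Dinur \cite{DD} bounded $h_1$ from below, for all coefficient groups, on a large class of bounded degree complexes. The resulting stability constant is still of order $1/t$, so nothing is learned once the deficiency is much larger than $1/t$.

For this distance the loss is real: one transposition on a lightest edge shows that $c\le 6/t$. One should instead count the edges of the near cover itself that are changed. One must also be allowed to add sheets, since otherwise stability fails whenever $\pi_1(X)$ is infinite, residually finite and has property (T) \cite{BL}. With these two conventions, taken from \cite{BL,CL1}, the loss disappears.

\begin{theorem}[Main, informal]
Let $X$ be a three-dimensional colored complex whose links are coboundary expanders and sufficiently good spectral expanders. Then a near cover of $X$ with deficiency $\eps$ is $O(\eps)$-close to a genuine cover, whatever the number of sheets. The analogous statement holds for unitary bundles.
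\end{theorem}

The precise statement is Theorem \ref{t:main}. Its main example is the following.

\begin{theorem}[Informal, see Theorem \ref{t:build}]
The same conclusions hold for the colored quotients of a Bruhat--Tits building of dimension at least three, if either the dimension or the residue field is large.
\end{theorem}

\subsection*{Motivation and earlier work}

\paragraph{Local to global expansion.}
Kaufman, Kazhdan and Lubotzky \cite{KKL} and Evra and Kaufman \cite{EK} derived cosystolic expansion over $\mathbb F_2$ from properties of links, and \cite{DD} does so for any group with the discrete metric. Chapman and Lubotzky \cite{CL1,CL2} introduced the version with permutation coefficients and the Hamming metric. They established it for complete complexes and spherical buildings, and proposed proving it for quotients of affine buildings. Theorem \ref{t:build} does this. The difficulty is that a near cover need not be an expander, so its errors may fill a region that has to be removed altogether.

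\paragraph{Stability of groups.}
Stability of the covers of $X$ amounts to flexible stability of $\pi_1(X)$ in permutations \cite{CL1}. De Chiffre, Glebsky, Lubotzky and Thom \cite{DGLT} proved stability of higher rank $p$-adic lattices in the Frobenius norm, where the total error must be small. They also constructed finite central extensions of such lattices that are not residually finite, the \emph{$p$-adic Deligne extensions}. Gohla and Thom \cite{GT} (see also \cite{CDL}) showed that these are not sofic, provided that the lattices are flexibly stable. Related conditional results appear in \cite{BB,Do}. Non-sofic and non-hyperlinear groups were recently constructed by other methods \cite{OAI,ALT}, so their existence is not new here. However, we know of no earlier infinite residually finite group with property (T) that was shown to be flexibly stable in either of our two senses.

\paragraph{The method and its limits.}
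Given a nearly flat bundle, we average its values on the edges of colors $0,3$ repeatedly. The result nearly factorizes in the link of every vertex of color $1$ or $2$. The top singular spaces of these factorizations become the fibers of a new bundle, which has half the defect. Iteration gives a flat bundle, and a rounding argument recovers permutations.

We do not reach every building of dimension at least three: finitely many pairs of a type and a residue field remain open. The method says nothing in dimension two. Also, even for the statement about covers, we need the links to expand with unitary coefficients.

\section{Formal definitions and statements of results}

\subsection{Preliminary definitions}

A \emph{colored complex} of dimension $d$ is a finite pure complex $X$ with vertex colors $0,\dots,d$, in which each top face (\emph{chamber}) has each color once. It carries a fully supported probability measure on chambers. A random vertex, edge or triangle is the face of a random chamber with uniformly chosen colors. For a set $I$ of colors, $X[I]$ is the subcomplex on these colors, with the marginal measure. The link $\lk(X,\sigma)$ has the conditional measure.

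We also admit finite quotients $X=\Lambda\backslash\widetilde X$ of a simplicial complex by a free color-preserving action. Faces of $X$ are then orbits, links are read in $\widetilde X$, and a function of several vertices of a chamber means a function of the face they span.

Let $\|A\|_2$ be the unnormalized Hilbert--Schmidt norm. For a random matrix $F$ put
\[
\|F\|=\big(\E\|F\|_2^2\big)^{1/2},
\]
and let $\|F\|_\infty$ be its largest operator norm. Matrices of different sizes are compared after padding with zeros. Constants in $O(\cdot)$ are absolute, and $F\approx_\delta G$ means $\|F-G\|=O(\delta)$.

A bipartite graph with random edge $(x,y)$ is a \emph{$\lambda$-expander} if $\|\E[f(x)\mid y]\|\le\lambda\|f\|$ whenever $\E f=0$. We call $X$ a \emph{local $\lambda$-expander} if $\lk(X,\sigma)[i,j]$ is a $\lambda$-expander for every nonempty face $\sigma$ and all colors $i\neq j$ outside $\sigma$.

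\subsection{Near covers and nearly flat bundles}

Let $G$ be $\U(n)$ or its subgroup $\Sym(n)$ of permutation matrices. A cochain $U\in C^1(X;G)$ assigns elements $U_{xy}=U_{yx}^{-1}$ to the oriented edges. Its \emph{defect} is
\[
\df(U)=\|U_{xy}U_{yz}-U_{xz}\|,
\]
taken over a random triangle. The cocycles $Z^1(X;G)$ are the cochains of defect zero. A two-dimensional colored complex is a \emph{$\beta$-coboundary expander} if for every $n$ and every $\U(n)$-valued cochain $U$ there are $g_x\in\U(n)$ with $\beta\|U_{xy}-g_xg_y^*\|\le\df(U)$.

Let $h(X;\U)$ be the supremum of the numbers $h$ with the following property: for every $n$ and $U\in C^1(X;\U(n))$ there are $m\ge n$ and $V\in Z^1(X;\U(m))$ such that
\[
h\,\|U_{xy}-V_{xy}\|\le\df(U).
\]
Define $h(X;\Sym)$ in the same way. Note that $m-n\le\|U_{xy}-V_{xy}\|^2$.

A cochain $\phi\in C^1(X;\Sym(t))$ is the same as a $t$-sheeted near cover $Y_\phi$, and the deficiency $m(Y_\phi)$ of \cite{DM} equals $\df(\phi)^2/2t$. So if $0<h<h(X;\Sym)$, there is a genuine cover $Y_\psi$ with $t'\geq t$ sheets such that
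\[
\Pr_{xy,\ i\le t'}\big[\,i>t\ \text{ or }\ \phi_{xy}(i)\ne\psi_{xy}(i)\,\big]\le \frac{2}{h^{2}}\,m(Y_\phi).
\]
In particular, the Cheeger constant in permutations of \cite{CL1,CL2} is at least $h(X;\Sym)^2/2$.

\subsection{Cover-stability from the links}

\begin{theorem}[expanding links $\rightarrow$ stability]\label{t:main}
There is an absolute constant $\kappa$ with the following property. Let $0<\beta\le\frac12$, and let $X$ be a connected three-dimensional colored complex. Suppose that $X$ is a local $\beta^\kappa$-expander and that its vertex links are $\beta$-coboundary expanders. Then
\[
h(X;\Sym)\ge\beta^\kappa\qquad\text{and}\qquad h(X;\U)\ge\beta^\kappa .
\]
\end{theorem}

\subsection{An example: Bruhat--Tits buildings}

A finitely presented group $\Lambda=\langle S\mid R\rangle$ is \emph{linearly flexibly stable in $\U$} if there is a constant $C$ such that for every $n$ and $\rho:S\to\U(n)$ there are $m\ge n$ and a homomorphism $\pi:\Lambda\to\U(m)$ with
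\[
\max_{x\in S}\|\rho(x)-\pi(x)\|_2\le C\max_{r\in R}\|\rho(r)-1\|_2 .
\]
Dividing by $\sqrt n$ gives flexible Hilbert--Schmidt stability. The same definition in $\Sym$ gives flexible stability in permutations.

\begin{theorem}\label{t:build}
There is an absolute constant $\kappa_1$ with the following property. Let $\B$ be the Bruhat--Tits building of an almost simple group of rank $d\ge3$ over a non-archimedean local field with residue field $\mathbb F_q$, and suppose that $\max(d,q)\ge\kappa_1$. Let a group $\Lambda$ act on $\B$ properly and cocompactly, preserving colors.
\begin{itemize}
\item[(i)] If the action is free, then $h(\Lambda\backslash\B;\Sym)$ and $h(\Lambda\backslash\B;\U)$ are at least a positive constant depending only on $d$.
\item[(ii)] In all cases, $\Lambda$ is linearly flexibly stable in $\Sym$ and in $\U$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{c:del}
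Let $g\ge3$ and $\max(g,p)\ge\kappa_1$. If a finite central extension of a cocompact lattice in $\mathrm{Sp}_{2g}(\mathbb Q_p)$ is not residually finite, then it is neither hyperlinear nor sofic. This applies to the Deligne extensions of \cite{DGLT} in this range.
\end{corollary}

Section \ref{s:tools} collects elementary estimates. Section \ref{s:link} contains the averaging argument in a single link. Theorem \ref{t:main} is proved for unitaries in Section \ref{s:unit} and for permutations in Section \ref{s:perm}. Buildings are treated in Section \ref{s:build}.

\section{Matrix and Expansion Estimates}\label{s:tools}

\paragraph{Matrices.}
For self-adjoint $A,B$ with orthonormal eigenvectors $e_i,e'_j$ and eigenvalues $a_i,b_j$,
\begin{equation}\label{e:eig}
\|f(A)R-Rf(B)\|_2^2=\sum_{i,j}|f(a_i)-f(b_j)|^2\,|\langle e_i,Re'_j\rangle|^2 .
\end{equation}
For a rectangular $A$ and $f(0)=0$, let $f\langle A\rangle$ be obtained by applying $f$ to the singular values of $A$. This is a corner of the odd extension of $f$, evaluated at $\left(\begin{smallmatrix}0&A\\A^*&0\end{smallmatrix}\right)$. Let $\chi_\alpha$ be the indicator of $(\alpha,\infty)$. We use three standard facts.
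\begin{itemize}
\item[(M1)] $\|f(A)R-Rf(B)\|_2\le \mathrm{Lip}(f)\|AR-RB\|_2$ and $\|f\langle A\rangle-f\langle B\rangle\|_2\le\mathrm{Lip}(f)\|A-B\|_2$.
\item[(M2)] $\int_0^\infty\|\chi_\alpha\langle A\rangle-\chi_\alpha\langle B\rangle\|_2^2\,\alpha\,d\alpha\le\|A-B\|_2(\|A\|_2+\|B\|_2)$.
\item[(M3)] If $A=V|A|$ with $V$ an isometry, then $V$ is an isometry nearest to $A$, and
$\|A-V\|_2\le\|A^*A-1\|_2=\|AA^*-VV^*\|_2$.
The ranks of partial isometries $W,W'$ differ by at most $\|W-W'\|_2^2$. If $V,V'$ are isometries with the same target, there is a unitary $g$ with $\|Vg-V'\|_2=O(\|VV^*-V'V'^*\|_2)$.
\end{itemize}
Here (M1) is immediate from \eqref{e:eig}. Connes' trick (M2) \cite{Co} follows from \eqref{e:eig}, its case of real scalars, and Cauchy--Schwarz. Fact (M3) follows from singular values and principal angles. When an isometry needs more room, we enlarge its target.

\paragraph{Expansion.}
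Let $\sigma$ be a face of the random chamber, possibly empty, and let $x,y$ be two further vertices. Suppose that given $\sigma$ they form a $\lambda$-expander, with $\lambda\le0.99$. Let $F$ be a function of $(\sigma,x)$, let $F'$ be a function of $(\sigma,y)$, and write $\bar F=\E[F\mid\sigma]$.
\begin{itemize}
\item[(E1)] For any functions $G,G'$ of $\sigma$,
\[
\|\E[F\mid\sigma,y]-\bar F\|\le\lambda\|F-G\|,\qquad
|\E\,\Tr(F^*F'-\bar F^*\bar F')|\le\lambda\|F-G\|\,\|F'-G'\| .
\]
\item[(E2)] There is a function $G$ of $\sigma$, with $G(\sigma)$ among the values $F(\sigma,\cdot)$, such that $\|F-G\|=O(\|F-F'\|)$.
\item[(E3)] If the values of $F$ are isometries of a fixed size and $FF^*\approx_\delta F'$, then $F\approx_\delta F_0(\sigma)\,g(\sigma,x)$ with $F_0$ an isometry and $g$ unitary.
\end{itemize}
Fact (E1) is the definition, applied entrywise. It gives $\|F-F'\|^2\ge(1-\lambda)\|F-\bar F\|^2$. Since two independent values of $F$ have mean square distance twice the variance, (E2) follows. For (E3), apply (E2) to $FF^*$ and use (M3).

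Encoding an integer $k\geq 0$ as a vector of $k$ ones followed by zeros, we may also apply (E2) to integers, with $\E|k-k'|$ in place of $\|F-F'\|^2$.

The next claim is Oppenheim's trickling down argument \cite{Op} with twisted coefficients. Given a cocycle $V$, call $f:X(0)\to\C^n$ \emph{parallel} if $f(x)=V_{xy}f(y)$ on all edges.

\begin{claim}\label{c:trickle}
Let $X$ be a connected three-dimensional local $\lambda$-expander with $\lambda\le\frac1{10}$, and let $V\in Z^1(X;\U(n))$. Every $f$ is within $O(\|f(x)-V_{xy}f(y)\|)$ of a parallel function. Moreover, the graphs $X[i,j]$ are $\frac13$-expanders.
\end{claim}

\begin{proof}
Put $Pf(x)=\E[V_{xy}f(y)\mid x]$. On $\lk(X,x)$ the function $g(y)=V_{xy}f(y)$ has mean $Pf(x)$. Subtracting from $g$ its mean on each color and using (E1), we get $\E\langle g(y),g(z)\rangle\le(1-\lambda)\|\E g\|^2+\lambda\|g\|^2$ over the edges $yz$ of the link. Averaging over $x$ gives
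\[
\langle f,Pf\rangle\le(1-\lambda)\|Pf\|^2+\lambda\|f\|^2 .
\]
Hence each eigenvalue of $P$ other than $1$ is at most $\lambda/(1-\lambda)\le\frac19$. This proves the first statement. For the second, take $V=1$ and test $P$ on functions that are supported on the colors $i,j$ and have mean zero on each.
\end{proof}

\begin{claim}\label{c:two}
Let $X$ be a $d$-dimensional local $0.99$-expander, and let $uv$ be its random edge of two given colors. Let $U$ be a cochain and $V$ a cocycle, both unitary or both permutation valued. Then there is a cocycle $V'$ of the same kind, of size at least that of $U$, with
\[
\|U_{xy}-V'_{xy}\|\le C_d\big(\df(U)+\|U_{uv}-V_{uv}\|\big).
\]
\end{claim}

\begin{proof}
Pad the smaller of $U,V$ by an identity block, at a cost of at most $\|U_{uv}-V_{uv}\|$. Below, $\approx$ allows an error of the stated order. For a vertex $x$ of any other color,
\[
U_{xu}V_{ux}\approx U_{xv}U_{vu}V_{ux}\approx U_{xv}V_{vx}.
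\]
By (E2), both sides are close to a group element $g_x$. Set $g_u=g_v=1$ and $V'_{xy}=g_xV_{xy}g_y^{-1}$. Then $U\approx V'$ on the edges through $u$ or $v$. On the remaining edges, $U_{xy}\approx U_{xu}U_{uy}\approx V'_{xy}$.
\end{proof}

\section{Averaging in a Link}\label{s:link}

Fix $0<\beta\le\frac12$. In this section and the next, $M$ is the least power of two that is at least $\beta^{-\kappa_0}$, where $\kappa_0$ is a sufficiently large absolute constant, and
\[
s=M^{-60},\qquad \lambda=s^5 .
\]
Implied constants do not depend on $\kappa_0$.

Let $L$ be a two-dimensional colored complex with random triangle $(a,v,b)$. Assume that $L$ is a $\beta$-coboundary expander, and that its vertex links and its three graphs $L[i,j]$ are $\lambda$-expanders. A \emph{kernel} is an $n\times n$ matrix function of $(a,b)$. It is a \emph{product of type $(\mu,B)$} if it equals $T(a)Z(b)^*$, where $T$ and $Z$ have any finite number of columns and
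\[
\|T\|_\infty^2,\ \|Z\|_\infty^2\le\mu,\qquad \|T-\E T\|^2,\ \|Z-\E Z\|^2\le B .
\]
Concatenating columns shows that types add under sums. They also scale under multiplication by positive numbers. A constant matrix of operator norm $\mu$ has type $(\mu,0)$.

Let $N_1(a,v)$, $N_2(a,v)$, $N_3(v,b)$, $N_4(v,b)$ be $n\times n$ contractions with $\|N_i-1\|\le\delta$. For a kernel $Q$ define
\begin{equation}\label{e:L}
\ell Q=\E\big[N_1\,\E[N_2Q\mid v,b]\;\big|\;a,b\big],\qquad
rQ=\E\big[\E[QN_3\mid a,v]\,N_4\;\big|\;a,b\big],\qquad \cL=\tfrac12(\ell+r).
\end{equation}
These operators increase neither $\|\cdot\|$ nor $\|\cdot\|_\infty$.

\begin{theorem}\label{t:link}
If $\|K\|_\infty\le1$ and $\|K-1\|\le\delta$, then $\cL^MK$ is within $O(s\delta)$ of a product of type $(2M,\delta^2/s^2)$.
\end{theorem}

The reason is that $\cL$ nearly preserves products, while any kernel that $\cL$ fails to shrink is itself nearly a product.

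\begin{claim}\label{c:pres}
Let $S$ be a product of type $(\mu,B)$, and put $\sqrt{B'}=\sqrt B+2\sqrt\mu\,\delta$. Then $\cL S$ is within $2\lambda\sqrt{\mu B'}$ of a product of type $(\mu,B')$.
\end{claim}

\begin{proof}
Write $S=TZ^*$, and put $T_1=\E[N_2T\mid v]$ and $T_2=\E[N_1T_1\mid a]$. Each of $N_2T$, $T_1$, $N_1T_1$, $T_2$ is within $\sqrt{B'}$ of $\E T$. The factor $Z(b)^*$ comes out of both expectations in $\ell S$. Two applications of (E1) therefore give $\|\ell S-T_2Z^*\|\le2\lambda\sqrt{\mu B'}$, and $T_2Z^*$ has type $(\mu,B')$. The operator $r$ is symmetric.
\end{proof}

\begin{claim}\label{c:partial}
Let $W(a,b)$ and $w(v)$ be $n\times n$ partial isometries, and let $P(a,v)$ and $R(v,b)$ be unitary. Put $\gamma=\|W-PwR\|$. Then $W$ is within $O(\gamma/\beta)$ of a product of type $(1,4\|W\|^2)$.
\end{claim}

\begin{proof}
Write $\approx$ for $\approx_\gamma$. We have $\E|\rk W-\rk w|\le\gamma^2$. Applying (E2) first given $a$ and then in $L$, we find $k\le n$ with $\E|\rk w-k|=O(\gamma^2)$. Adding or deleting singular directions gives $w\approx w_1w_2^*$, where $w_1(v),w_2(v)$ are isometries with $k$ columns.

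Thus $W\approx F_1G_1^*$ for the isometries $F_1=Pw_1$ and $G_1=R^*w_2$. It follows that $F_1F_1^*\approx WW^*$ and $G_1G_1^*\approx W^*W$. By (E3),
\[
F_1\approx F(a)\,g_{av},\qquad G_1\approx G(b)\,g_{bv},
\]
with $F,G$ isometries and $g_{av},g_{bv}\in\U(k)$. Let $g_{ab}$ be a unitary nearest to $F^*WG$. Then $g_{ab}\approx g_{av}g_{bv}^*$ and $W\approx Fg_{ab}G^*$. So $g$ is a cochain of defect $O(\gamma)$, and $g_{ab}\approx_{\gamma/\beta}g_ag_b^*$ for some unitaries $g_a,g_b$.

The product $S=(Fg_a)(Gg_b)^*$ has type $(1,k)$ and is within $O(\gamma/\beta)$ of $W$. If $k>4\|W\|^2$, then $\|S\|>2\|W\|$, and the zero kernel is closer to $W$ than $S$ is.
\end{proof}

\begin{claim}\label{c:gap}
Suppose that $\|Q\|_\infty\le M$ and $\|\cL Q\|\ge(1-M^{-1/2})\|Q\|$. Then there is a product $S$ of type $(\|Q\|_\infty,\,2\|Q\|^2/s)$ with
$\|Q-S\|\le2^{-61}\|Q\|+O(s\delta)$.
\end{claim}

\begin{proof}
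Put $\rho=M^{-1/4}$ and $Q'=\E[N_2Q\mid v,b]$. Then $\|Q'\|\ge\|\ell Q\|\ge(1-2\rho^2)\|Q\|$, so
\[
\|N_2Q-Q'\|^2=\|N_2Q\|^2-\|Q'\|^2\le4\rho^2\|Q\|^2 .
\]
Write $N_2=P^*|N_2|$ with $P(a,v)$ unitary. Then $\|P-1\|\le2\delta$. Since $(1-|N_2|)^2\le1-|N_2|^2$,
\[
\|(P^*-N_2)Q\|^2\le\|Q\|^2-\|N_2Q\|^2\le4\rho^2\|Q\|^2 .
\]
So $P^*Q$ is within $4\rho\|Q\|$ of a function of $(v,b)$. In the same way there is a unitary $R(v,b)$, within $2\delta$ of $1$, such that $QR^*$ is within $4\rho\|Q\|$ of a function of $(a,v)$. Hence $P^*QR^*$ is close to functions of both kinds, and (E2) gives $\xi(v)$ with
\begin{equation}\label{e:xi}
\|Q-P\xi R\|=O(\rho\|Q\|).
\end{equation}

Let $f(x)=\min(x,s)$ and $W_\alpha=\chi_\alpha\langle Q\rangle$, so that
\[
Q=f\langle Q\rangle+\int_s^{\infty}W_\alpha\,d\alpha .
\]
The integrand takes finitely many values and vanishes for $\alpha\ge\|Q\|_\infty$. We approximate the two terms separately.

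By (M1) and \eqref{e:xi}, $f\langle Q\rangle$ is within $O(\rho\|Q\|)$ of $Pf\langle\xi\rangle R$. The latter is within $4s\delta$ of $f\langle\xi\rangle$, a function of $v$. Using (E2) twice, we find that $f\langle Q\rangle$ is within $O(\rho\|Q\|+s\delta)$ of one of its own values, say $S_0$.

For each $\alpha\geq s$, apply Claim \ref{c:partial} to $W_\alpha$ and $\chi_\alpha\langle\xi\rangle$, obtaining a product $S_\alpha$. By (M2) and \eqref{e:xi},
\[
\int_s^\infty\|W_\alpha-S_\alpha\|^2\,\alpha\,d\alpha=O(\beta^{-2}\rho\|Q\|^2).
\]
Put $S=S_0+\int_s^\infty S_\alpha\,d\alpha$. Cauchy--Schwarz on $[s,M]$ gives
\[
\|Q-S\|=O\big(\beta^{-1}\sqrt{\rho\log M}\,\|Q\|+s\delta\big).
\]
For large $\kappa_0$ the coefficient of $\|Q\|$ is at most $2^{-61}$. Finally, $\int_s^\infty4\|W_\alpha\|^2d\alpha\le\frac4s\int_0^\infty\|W_\alpha\|^2\alpha\,d\alpha=2\|Q\|^2/s$, so $S$ has the stated type.
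\end{proof}

\paragraph{Proof of Theorem \ref{t:link}.}
We construct products $S_j$, starting with $S_0=1$, and put $Q_j=\cL^jK-S_j$. Let $C\ge2$ be a large absolute constant. At step $j$, if
\[
\|Q_j\|>Cs\delta\quad\text{and}\quad\|\cL Q_j\|>(1-M^{-1/2})\|Q_j\|,
\]
we first make a \emph{correction}: we add to $S_j$ the product that Claim \ref{c:gap} gives for $Q_j$. This multiplies $\|Q_j\|$ by at most $2^{-60}$. In either case we then apply $\cL$ to the current product, and let $S_{j+1}$ be the approximation given by Claim \ref{c:pres}.

We check by induction that after $j\le M$ steps, $J$ of them with corrections, we have $2^J\le M$ and
\[
S_j\text{ has type }\big(2^{J+1}-1,\ 16j^2\delta^2/s\big),\qquad \|Q_j\|\le2^{-60J}\delta+js\delta/M .
\]
If $2^J=M$, then $\|Q_j\|\le2s\delta$ and no correction is made. Otherwise $\|Q_j\|_\infty\le2^{J+1}\le M$, so Claim \ref{c:gap} is applicable. A correction raises $\mu$ by at most $2^{J+1}$, and raises $\sqrt B$ by at most $3\delta/\sqrt s$ because $\|Q_j\|\le2\delta$. Claim \ref{c:pres} raises $\sqrt B$ by at most $\delta/\sqrt s$, and its error is at most $2\lambda\sqrt{2M}\,\delta/s\le s\delta/M$. This completes the induction.

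At every step,
\[
\|Q_{j+1}\|\le\max\big((1-M^{-1/2})\|Q_j\|,\ Cs\delta\big)+s\delta/M .
\]
As $(1-M^{-1/2})^M\le s$, we conclude that $\|Q_M\|=O(s\delta)$. \qed

\section{Proof of Theorem \ref{t:main} for Unitaries}\label{s:unit}

Choose $\kappa$ so large that $\beta^\kappa\le\lambda$. Denote the random chamber of $X$ by $(a,u,v,b)$, with colors $0,1,2,3$. The letter $w$ stands for either $u$ or $v$.

\begin{theorem}\label{t:step}
For every $U\in C^1(X;\U(n))$ with $\df(U)=\eps$ there are $m\ge0$ and $U'\in C^1(X;\U(m))$ such that
\[
\df(U')\le\eps/2,\qquad\|U_{uv}-U'_{uv}\|=O(M^{11}\eps).
\]
\end{theorem}

This suffices. Iterating, we get cochains whose defects tend to zero and whose successive distances on the edges $uv$ have sum $O(M^{11}\eps)$. Their sizes are eventually constant, so a subsequence converges to a cocycle $V$ with $\|U_{uv}-V_{uv}\|=O(M^{11}\eps)$. Claim \ref{c:two} now gives $h(X;\U)=\Omega(M^{-11})$, which is at least a fixed power of $\beta$. We prove Theorem \ref{t:step} in four steps.

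\paragraph{Step 1: A kernel that factorizes in two kinds of links.}
For a kernel $Q(a,b)$ put
\[
Q_1=\E[U_{va}Q\mid v,b],\qquad Q_2=\E[U_{uv}Q_1\mid u,b],\qquad \ell Q=\E[U_{au}Q_2\mid a,b].
\]
Define $r$ by taking adjoints and exchanging the roles of $a$ and $b$. Let $\cL=\frac12(\ell+r)$ and $K=\cL^MU_{ab}$. Each application of $\cL$ increases the distance from $U_{ab}$ by $O(\eps)$. So all the iterates are contractions within $O(M\eps)$ of $U_{ab}$.

Let $Q$ be one of these iterates. Write $\E_z$ for the average over $z$ with the other three vertices fixed. If a function $F$ of three vertices $x,y,z$ is within $O(M\eps)$ of $U_{xy}$, then $\E[F\mid x,y]\approx_{\lambda M\eps}\E_zF$ by (E1). Put
\[
N_{av}=\E[U_{au}U_{uv}\mid a,v],\qquad N_{ua}=\E[U_{uv}U_{va}\mid u,a].
\]
Using this observation and the tower rule repeatedly, we obtain, with errors $O(\lambda M\eps)$,
\begin{align*}
\ell Q&\approx\E[U_{au}U_{uv}Q_1\mid a,b]\approx\E[N_{av}Q_1\mid a,b]\approx\E_v\big[N_{av}\,\E_a[U_{va}Q]\big]=:\ell_uQ,\\
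Q_2&\approx\E[U_{uv}U_{va}Q\mid u,b]\approx\E[N_{ua}Q\mid u,b]\approx\E_a[N_{ua}Q],\\
\ell Q&\approx\E_u\big[U_{au}\,\E_a[N_{ua}Q]\big]=:\ell_vQ .
\end{align*}
The operator $\ell_w$ acts within $\lk(X,w)$, and is a contraction on functions of $(w,a,b)$. Treating $r$ in the same way, we get operators $\cL_w$ with $\|K-\cL_w^MU_{ab}\|=O(\lambda M^2\eps)$.

In $\lk(X,w)$, replace each matrix $A_{xy}$ attached to an edge by $U_{wx}A_{xy}U_{yw}$. Then $\cL_w$ takes the form \eqref{e:L}. The four matrices $N_i$ and the initial kernel are within some $\delta_w$ of $1$, where $\E\delta_w^2=O(\eps^2)$. Apply Theorem \ref{t:link} and undo the replacement. This yields $T_w(a)$ and $Z_w(b)$ such that
\begin{gather}
\|K\|_\infty\le1,\qquad K\approx_{M\eps}U_{ab},\qquad K\approx_{s\eps}T_wZ_w^*,\label{e:K}\\
\|T_w\|_\infty^2,\ \|Z_w\|_\infty^2\le2M,\qquad T_w\approx_{\eps/s}U_{aw}C_w,\qquad Z_w\approx_{\eps/s}U_{bw}D_w .\label{e:TZ}
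\end{gather}
Here $C_w,D_w$ depend only on $w$ and have operator norm at most $\sqrt{2M}$.

\paragraph{Step 2: New fibers over the colors $1$ and $2$.}
For $\sigma\in\{u,v,uv\}$ let
\[
\cH_\sigma=L^2\big(\lk(X,\sigma)[0];\C^n\big)\oplus L^2\big(\lk(X,\sigma)[3];\C^n\big).
\]
The formula $(x,x')\mapsto(T_w(\cdot)x,Z_w(\cdot)x')$ defines an operator $\bT_w$ into $\cH_w$, and an operator $\bT'_w$ into $\cH_{uv}$. Both have norm at most $\sqrt{2M}$. With $\Theta(x,x')=(x',x)$, put
\[
\bS_w=\bT_w\Theta\bT_w^*,\qquad \bS'_w=\bT'_w\Theta\bT_w'^*,\qquad \bR_w=\bT'_w\Theta\bT_w^* .
\]
Thus $\bS_w$ is self-adjoint, and its off-diagonal block is the integral operator with kernel $T_w(a)Z_w(b)^*$ on \emph{all} pairs $a,b$ in the link. Define $\bS^0_w$ likewise from $U_{aw}$ and $U_{bw}$. Its eigenvalues lie in $\{0,\pm1\}$, and its $1$-eigenspace is the range of the isometry $\Xi_w^0=(U_{aw},U_{bw})/\sqrt2$. We claim that
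\begin{equation}\label{e:three}
\bT_w'^*\bT'_w\approx_{s\eps}\bT_w^*\bT_w,\qquad \bS'_u\approx_{s\eps}\bS'_v,\qquad \bS_w\approx_{M\eps}\bS_w^0 .
\end{equation}
By \eqref{e:TZ}, $T_w^*T_w$ and $Z_w^*Z_w$ are within $O(\sqrt M\eps/s)$ of functions of $w$. So the first estimate follows from (E1).

For the second, take $T=(T_u,T_v)$ and $Z=(Z_u,-Z_v)$. On edges, $\|TZ^*\|=O(s\eps)$ by \eqref{e:K}. By \eqref{e:TZ} we have $T\approx_{\eps/s}U_{au}(C_u,U_{uv}C_v)$, so $T^*T$ is within $O(\sqrt M\eps/s)$ of a function of $uv$. The same holds for $Z^*Z$. Now $\|TZ^*\|_2^2=\Tr(T^*T\,Z^*Z)$. By (E1), making $a$ and $b$ independent given $uv$ changes the mean of this quantity by $O(\lambda M\eps^2/s^2)=O(s^2\eps^2)$. For independent $a,b$ that mean is $\frac12\|\bS'_u-\bS'_v\|^2$. The third estimate is proved in the same way in $\lk(X,w)$, with $T=(T_w,U_{aw})$ and $Z=(Z_w,-U_{bw})$.

Put $\eta=M^{-10}$ and $\omega=M^{-50}$. By \eqref{e:three} and \eqref{e:eig}, the expected number of eigenvalues of $\bS_u$ and $\bS_v$ in $[1-2\eta,1-\eta]$ is $O(M^{22}\eps^2)$. Choose a subinterval $(\tau-\omega,\tau]$ in which this expected number is $O(M^{-18}\eps^2)$.

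Let $\Xi_w:\C^{m_w}\to\cH_w$ be an isometry onto the spectral subspace of $\bS_w$ for $(\tau,\infty)$. Thus $\bS_w\Xi_w=\Xi_w\Sigma_w$ with $\Sigma_w\ge\tau$. By \eqref{e:eig}, $\|\chi_\tau(\bS_w)-\chi_\tau(\bS^0_w)\|\le\|\bS_w-\bS_w^0\|/\eta$. So by (M3) we can choose $\Xi_w$ with
\begin{equation}\label{e:close}
\Xi_w\approx_{M^{11}\eps}\Xi_w^0 .
\end{equation}

Let $\Xi'_w$ be the restriction of $\Xi_w$ to $\lk(X,uv)$, and drop the subscript $w$ for a moment. We have $\Xi=\bT Y$, where $Y=\Theta\bT^*\Xi\Sigma^{-1}$ has operator norm $O(\sqrt M)$. Hence $\Xi'=\bT'Y=\bR\,\Xi\Sigma^{-1}$. The first estimate in \eqref{e:three} gives, with errors $O(Ms\eps)$,
\begin{equation}\label{e:R}
\Xi'^*\Xi'\approx1,\qquad \bS'\bR\approx\bR\bS,\qquad \bR\bR^*\approx\bS'^2 .
\end{equation}
Let $\varphi$ be $0$ below $\tau-\omega$, be $1$ above $\tau$, and be linear in between. The function $f(x)=\varphi(x)/x^2$ is bounded by $4$ and is $O(1/\omega)$-Lipschitz. Outside $(\tau-\omega,\tau]$ it agrees with $f_0(x)=\chi_\tau(x)/x^2$. Since $\|\bR\|_\infty\le2M$,
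\[
\Xi'\Xi'^*=\bR f_0(\bS)\bR^*\ \approx_{M^{-7}\eps}\ \bR f(\bS)\bR^*\ \approx_{M^2s\eps/\omega}\ f(\bS')\bR\bR^*\ \approx_{Ms\eps}\ \varphi(\bS').
\]
The three estimates use, in order, the choice of $\tau$, (M1) with \eqref{e:R}, and \eqref{e:R}. Moreover $\varphi(\bS'_u)\approx_{s\eps/\omega}\varphi(\bS'_v)$ by (M1) and \eqref{e:three}. Therefore
\begin{equation}\label{e:match}
\Xi'_u\Xi_u'^*\approx_{M^{-7}\eps}\Xi'_v\Xi_v'^* .
\end{equation}

\paragraph{Step 3: The new fibers are almost entirely visible from an edge $ab$.}
Again drop the subscript $w$, and write $\Xi=(y(a),z(b))/\sqrt2$. The columns of $y$ and $z$ span corresponding singular subspaces of the integral operator, so
\[
\E[y^*y\mid w]=\E[z^*z\mid w]=1,\qquad y\Sigma=T\,\E[Z^*z\mid w],\qquad z\Sigma=Z\,\E[T^*y\mid w].
\]
In particular $\|y\|_\infty,\|z\|_\infty\le4M$. Let $p(a)$ and $p'(b)$ be the spectral projections of $y^*y$ and $z^*z$ for $[0,\frac12]$. We show that these projections are small and that they rarely overlap.

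By \eqref{e:three}, $\Xi=\bS\Xi\Sigma^{-1}\approx_{M\eps}\bS^0\Xi\Sigma^{-1}$. So $y$ is within $O(M\eps)$ of $U_{aw}$ times a function of $w$ of operator norm at most $2$. Hence $y^*y$ is within $O(M^2\eps)$ of a function of $w$, and therefore of its conditional mean $1$. The same holds for $z^*z$. Consequently
\begin{equation}\label{e:p}
\|p\|,\ \|p'\|=O(M^2\eps).
\end{equation}

Next, $z$ is $Z$ times a function of $w$ of operator norm $O(\sqrt M)$. By (E1), \eqref{e:TZ} and \eqref{e:K},
\[
y\Sigma\ \approx_{s\eps}\ T\,\E[Z^*z\mid w,a]\ \approx_{Ms\eps}\ \E[Kz\mid w,a]=:\tilde y .
\]
As $K$ is a contraction, $\tilde y^*\tilde y\le\E[z^*z\mid w,a]$, and the right side is within $O(\lambda M^2\eps)$ of $1$. It follows that $y^*y\le\tau^{-2}+H$ for a self-adjoint $H$ with $\|H\|=O(M^2s\eps)$. By monotonicity of eigenvalues, $\|(y^*y-\tau^{-2})_+\|\le\|H\|$. Functional calculus gives
\[
p\le2(\tau^{-2}-y^*y)+2(y^*y-\tau^{-2})_+ .
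\]
Averaging over $a$, we get $\E[p\mid w]\le O(\eta)+H'$ with $\|H'\|=O(M^2s\eps)$. By (E1) and \eqref{e:p},
\begin{equation}\label{e:pp}
\E\,\Tr(pp')\le O(\eta)\|p'\|^2+\|H'\|\,\|p'\|+\lambda\|p\|\,\|p'\|=O(M^{-6}\eps^2).
\end{equation}

Let $F_w$ be the $2n\times m_w$ matrix obtained by stacking $y(a)/\sqrt2$ and $z(b)/\sqrt2$. It is a function of $(a,b,w)$, and $F_w^*F_w\ge\frac14(2-p-p')$. The eigenvalues of $p+p'$ above $1$ are the numbers $1+\cos\theta_i$, where $\theta_i$ are the principal angles and $\sum\cos^2\theta_i=\Tr(pp')$. So at most $4\Tr(pp')$ of them exceed $\frac32$. By \eqref{e:pp},
\begin{equation}\label{e:few}
\E\,\#\{\text{eigenvalues of }F_w^*F_w\text{ below }\tfrac18\}=O(M^{-6}\eps^2).
\end{equation}

\paragraph{Step 4: The new cochain.}
By \eqref{e:R} and (M3), $\Xi'_w$ is within $O(Ms\eps)$ of an isometry $V_w$. By \eqref{e:match}, $V_uV_u^*\approx_{M^{-7}\eps}V_vV_v^*$, so $\E|m_u-m_v|=O(M^{-14}\eps^2)$. Claim \ref{c:trickle} and (E2) give an integer $m$ with $\E|m_w-m|=O(M^{-14}\eps^2)$.

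Bring $\Xi_w$, and with it $\Xi'_w$ and $F_w$, to $m$ columns by deleting the last columns or appending zero columns. Do the same with $V_w$, but appending orthonormal columns. Estimate \eqref{e:close} survives, and so does \eqref{e:few}, by interlacing. The isometries $V_w$ remain within $O(M^{-7}\eps)$ of $\Xi'_w$, and their range projections remain that close to each other. So (M3) provides $U'_{uv}\in\U(m)$ with
\begin{equation}\label{e:par}
\|F_uU'_{uv}-F_v\|=\|\Xi'_uU'_{uv}-\Xi'_v\|=O(M^{-7}\eps).
\end{equation}

Let $F^0_w$ be the isometry obtained by stacking $U_{aw}/\sqrt2$ and $U_{bw}/\sqrt2$. By \eqref{e:close} and \eqref{e:par}, with errors $O(M^{11}\eps)$,
\[
F^0_uU'_{uv}\approx F_uU'_{uv}\approx F_v\approx F^0_v\approx F^0_uU_{uv}.
\]
Thus the first $n$ rows of $U'_{uv}$ are close to $U_{uv}$. Also $|m-n|=O(M^{22}\eps^2)$ by \eqref{e:close}. Hence $\|U_{uv}-U'_{uv}\|=O(M^{11}\eps)$.

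It remains to define $U'$ on the other edges. Put $\gamma=M^{-3}\eps$ and $f(x)=\min(3x,1)$. By \eqref{e:few}, $f\langle F_w\rangle$ is within $O(\gamma)$ of an isometry $\Phi_w$ that depends on $(a,b,w)$. By (M1) and \eqref{e:par}, $\Phi_uU'_{uv}\approx_\gamma\Phi_v$, and so $\Phi_u\Phi_u^*\approx_\gamma\Phi_v\Phi_v^*$. Apply (E3) with $\sigma=ab$, and then (M3). We obtain an isometry $\Phi(a,b)$ and unitaries $g_u(a,b,u)$, $g_v(a,b,v)$ with $\Phi_w\approx_\gamma\Phi g_w$. Therefore
\[
g_uU'_{uv}\approx_\gamma g_v .
\]
On $\lk(X,a)$, assign $g_u$, $g_v$, $U'_{uv}$ to the edges $bu$, $bv$, $uv$. These cochains have root mean square defect $O(\gamma)$. Coboundary expansion of $\lk(X,a)$ gives unitaries $U'_{ua},U'_{va}$ with $U'_{uv}\approx_{\gamma/\beta}U'_{ua}U'_{av}$.

Now $U'$ is a cochain on $X[0,1,2]$ of defect $O(\gamma/\beta)$. Coboundary expansion of the links $\lk(X,b)$ extends it to $X$, with defect $O(\gamma/\beta^2)$. For large $\kappa_0$ this is at most $\eps/2$. \qed

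\section{Proof of Theorem \ref{t:main} for Permutations}\label{s:perm}

We round a flat bundle to a cover. The argument is in the spirit of the rounding of uniform almost actions by Becker and Chapman \cite{BC}.

Let $\phi$ be a permutation cochain. Section \ref{s:unit} gives $V\in Z^1(X;\U(n))$ within $\delta=O(M^{11}\df(\phi))$ of $\phi$. Adding trivial sheets, we may assume that $\phi$ also has size $n$. It suffices to find a permutation cocycle of size at least $n$ within $O(\delta)$ of $\phi$.

Let $\rho(g)=g\otimes g\otimes\bar g\otimes\bar g$ and $\Omega=\sum_ie_i^{\otimes4}$. For a line spanned by a unit vector $\xi$, put $N(\xi)=1-\sum_i|\xi_i|^4$. Then
\[
\|\rho(g)\Omega-\Omega\|^2=2\sum_iN(ge_i)\qquad(g\in\U(n)).
\]
Permutations fix $\Omega$. Replacing one tensor factor at a time gives $\|\rho(V_{xy})\Omega-\Omega\|=O(\delta)$. By Claim \ref{c:trickle}, the cocycle $\rho(V)$ has a parallel function $\Omega_x$ such that $\delta_x=\|\Omega_x-\Omega\|$ satisfies $\E\delta_x^2=O(\delta^2)$.

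Let $o$ be a vertex minimizing $\delta_x$. Let $h_x$ be the product of $V$ along a fixed path from $o$ to $x$, with $h_o=1$. Let $H$ be the compact group generated by the elements $h_xV_{xy}h_y^{-1}$. For $g\in H$ we have $\rho(gh_x)\Omega_x=\Omega_o$, so $\|\rho(gh_x)\Omega-\Omega\|\le2\delta_x$. The $H$-invariant function $p(\xi)=\int_HN(g\xi)\,dg$ therefore satisfies
\begin{equation}\label{e:sum}
\sum_ip(h_xe_i)\le2\delta_x^2 .
\end{equation}

Measure the distance between lines by the sine of their angle. Then $N(\xi)$ is at least the squared distance from $\xi$ to the nearest coordinate axis. So for random $g\in H$, the line $g\xi$ is within $\frac1{10}$ of an axis with probability at least $1-100p(\xi)$. Call $\xi$ \emph{good} if $p(\xi)\le\frac1{400}$. Any two good lines are brought near axes by a common $g$, so their distance is at most $\frac15$ or at least $\frac45$. Being at distance at most $\frac15$ is thus an equivalence relation on good lines. Its classes form a finite $H$-set $\mathcal C$.

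To bound $|\mathcal C|$, let $p(c)$ be the infimum of $p$ on the class $c$. Say that $g$ \emph{displays} $c$ if some line of $gc$ is within $\frac1{10}$ of an axis $e_i$. This has probability at least $1-100p(c)\ge\frac34$. For a fixed $g$, distinct classes use distinct axes. Moreover $p(e_i)\ge p(c)$, since $e_i$ either belongs to $gc$ or is not good. Averaging over $g$ and using \eqref{e:sum},
\[
\sum_c\big(1-100p(c)\big)\le n,\qquad \tfrac34\sum_cp(c)\le\sum_ip(e_i)=O(\delta^2).
\]
Hence $|\mathcal C|\le n+O(\delta^2)$. Add fixed points if necessary, so that $t'=|\mathcal C|\ge n$.

For each $x$ choose a bijection $\iota_x:[t']\to\mathcal C$ that sends $i\le n$ to the class of $h_xe_i$ whenever this line is good. These classes are distinct, as the lines are orthogonal. Then
\[
\psi_{xy}=\iota_x^{-1}\,(h_xV_{xy}h_y^{-1})\,\iota_y
\]
is a permutation cocycle. Suppose that $\phi_{xy}(i)=j$, that $h_ye_i$ and $h_xe_j$ are good, and that $\|V_{xy}e_i-e_j\|\le\frac15$. Then $\psi_{xy}(i)=j$. By \eqref{e:sum} and $\|\phi-V\|=O(\delta)$, the expected number of other indices $i$ is $O(\delta^2)$. So $\|\phi-\psi\|=O(\delta)$, and Theorem \ref{t:main} follows after increasing $\kappa$. \qed

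\section{The Stability of Affine Buildings}\label{s:build}

We refer to \cite{AB} for buildings. The link $\Delta$ of a nonempty face of $\B$ is a finite spherical building with a chamber-transitive group of color-preserving automorphisms. Every panel lies in at least $q+1$ chambers. Since $d\ge3$, the Coxeter numbers $m_{ij}$ are $2$, $3$ or $4$. Put
\[
\theta=\frac{2\sqrt q}{q+1}\le\frac{2\sqrt2}3 .
\]
The first claim uses the angle method of \cite{DJ,Ka}.

\begin{claim}\label{c:spec}
If the colors $i,j$ are at distance at least $k\ge1$ in the diagram of $\Delta$, then $\Delta[i,j]$ is a $\theta^{k/2}$-expander.
\end{claim}

\begin{proof}
On functions of a chamber, let $E_i$ average over the vertex of color $i$, and put $P_i=1-E_i$. A residue of type $\{i,j\}$ is a generalized $m_{ij}$-gon, with parameters $l,l'\ge q$. For $m_{ij}=2,3,4$ its normalized second singular value $\lambda_{ij}$ is respectively \cite{FH}
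\[
0,\qquad\frac{\sqrt l}{l+1},\qquad\sqrt{\frac{l+l'}{(l+1)(l'+1)}} .
\]
In each case $\lambda_{ij}\le\theta\cos(\pi/m_{ij})$. Two projections and their complements have the same nontrivial principal angles, so $\langle P_if,P_jf\rangle\ge-\lambda_{ij}\|P_if\|\|P_jf\|$ for real $f$. The cosine matrix of a spherical diagram is positive definite. Hence $H=\sum P_i$ satisfies
\[
\|Hf\|^2\ge(1-\theta)\sum_i\|P_if\|^2=(1-\theta)\langle Hf,f\rangle ,
\]
and so $H\ge1-\theta$ on functions of mean zero. If such an $f$ depends only on the vertex $x_i$ of color $i$, then
\[
(1-\theta)\|f\|^2\le\|P_if\|^2\le\|f\|^2-\|\E[f\mid x_j]\|^2 .
\]
This is the case $k=1$. The diagram is a forest, and colors in different components of a residue are independent. So the vertices along a path in the diagram form a Markov chain, and the bounds multiply.
\end{proof}

For coboundary expansion we use the cone method \cite{Gr,LMM}, as in \cite{DM}, with cones built from projections. Let $J$ be three colors of $\Delta$, and fix a chamber $c$. The \emph{gate} of a face $\sigma$ is the unique chamber containing $\sigma$ that is nearest to $c$. Let $\pi(\sigma)$ be the face of this gate with colors $J$. A \emph{move} replaces a triangle $\tau$ of $\Delta[J]$ by $\pi(e)\ne\tau$, where $e$ is an edge of $\tau$. Each move brings the gate closer to $c$. Let $D$ be the maximal length of a sequence of moves; it is bounded in terms of $d$.

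\begin{claim}\label{c:cone}
$\Delta[J]$ is a $\beta$-coboundary expander with $1/\beta=O(D2^D)$.
\end{claim}

\begin{proof}
Let $\sigma\subset\tau$ be empty or a vertex, and suppose that no move along an edge containing $\sigma$ is possible. Then the gate of $\tau$ is the gate of each of its panels that contain $\sigma$. It is therefore the gate of $\sigma$, and $\tau=\pi(\sigma)$.

A sequence of moves determines an edge path: join the vertices of the first color in consecutive triangles through their common edge. All maximal sequences from $\tau$ end at $\pi(\emptyset)$. Let $R_j$ bound the number of triangles needed to deform one such path into another, when no sequence from $\tau$ is longer than $j$.

The first moves of two such sequences use edges with a common vertex $x$. Continue each of these moves by moves along edges containing $x$, until $\pi(x)$ is reached. The two continuations lie in the star of $x$, so their paths differ by $O(D)$ triangles. Complete both by the same maximal sequence from $\pi(x)$. Comparing each original sequence with its continuation after the common first move, we get $R_j\le2R_{j-1}+O(D)$.

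For a vertex $x$, let $p_x$ be the path that starts at $x$ and follows a fixed maximal sequence from $\pi(x)$. Given an edge $xy\subset\tau$, compare the maximal sequences from $\tau$ that go to $\pi(x)$ in the star of $x$ and to $\pi(y)$ in the star of $y$. This fills the loop formed by $xy$, $p_x$ and $p_y$ with at most $R=O(D2^D)$ triangles.

Now let $U$ be a unitary cochain and $g$ a uniformly random color-preserving automorphism. Let $\gamma_{gx}$ be the product of $U$ along $gp_x$. Then $\|U_{gx,gy}-\gamma_{gx}\gamma_{gy}^*\|_2$ is at most the sum of the defects on the translated filling. Each translated triangle is uniformly distributed, so the root mean square of this sum is at most $R\,\df(U)$. Some $g$ does at least as well.
\end{proof}

We now choose a set $I$ of four colors. For $d<100$ the choice is arbitrary. For $d\ge100$ the diagram is $\widetilde A_d$, $\widetilde B_d$, $\widetilde C_d$ or $\widetilde D_d$. In the first case let $I$ cut the cycle into four nearly equal arcs. Otherwise let $I$ cut the long path into five nearly equal parts. The colors of $I$ are then at distance at least $d/6$ from each other.

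\begin{claim}\label{c:sort}
Let $d\ge100$, let $\Delta$ be the link of a vertex with color in $I$, and let $J$ be the other three colors of $I$. Then $D=O(1)$.
\end{claim}

\begin{proof}
Record a triangle by the Weyl distance from $c$ to its gate. A move replaces this element by the shortest element of a parabolic coset. The Weyl group has at most two factors, which may be treated separately. In each factor an element is a list of at most $2d$ distinct numbers: a permutation, or a signed permutation written symmetrically. The colors $J$ cut the list into at most seven blocks, each of size at least $d/6$.

There are at most three kinds of moves. Each sorts two adjacent blocks (and their mirror images, in the signed case), or the three middle blocks. In type $D$ the two central entries may end up exchanged, which does not affect the contents of the blocks. Every move changes these contents.

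Fix a set of kinds, and call a stretch of moves a \emph{round} if it uses exactly these kinds. Consider a maximal run of blocks linked by these kinds, with sizes $l_1,\dots,l_h$. Fix a threshold, and let $P_i$ count the entries above it in the first $i$ blocks. No move increases $P_i$, and $P_0,P_h$ stay fixed. After a round,
\[
P_i\le\max\big(P^{\rm old}_{i-1},\ P^{\rm old}_{i+1}-l_{i+1}\big)\qquad(0<i<h).
\]
Unfold this over $40$ consecutive rounds, as a maximum over walks that start at $i$ and stop at $0$ or $h$. A walk that stops contributes at most $\max(0,P_h-\sum_{j>i}l_j)$, which is the value of $P_i$ in the sorted run. Any other walk has at least $16$ steps to the right, and contributes at most $2d-16d/6<0$.

This holds for every threshold, so after $40$ rounds no move of these kinds is possible. Induction on the number of kinds in use bounds the length of a sequence by an absolute constant.
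\end{proof}

\paragraph{Proof of Theorem \ref{t:build}.}
For $d\ge100$, Claims \ref{c:spec}--\ref{c:sort} show that $\B[I]$ is a local $\theta^{d/12}$-expander whose vertex links are $\beta$-coboundary expanders, with $\beta$ absolute. For $d<100$ the same holds with $\theta^{1/2}$ in place of $\theta^{d/12}$. The spectral bound tends to zero as $\max(d,q)\to\infty$. So the local hypotheses of Theorem \ref{t:main} hold when $\kappa_1$ is large, even if $\beta$ is decreased by a constant factor. Also, $\B[I]$ is simply connected, since the subcomplex of a building on a set of at least three colors is shellable \cite{Bj}.

(i) Let $X=\Lambda\backslash\B$, and let $U$ be a cochain on $X$. Theorem \ref{t:main} gives a cocycle $V$ on $X[I]$ near the restriction of $U$. Both $X[I]$ and $X$ have fundamental group $\Lambda$, so $V$ extends to a cocycle on $X$. By Claim \ref{c:spec}, $X$ is a local $0.99$-expander, and Claim \ref{c:two} completes the proof.

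(ii) Let $N$ be a common multiple of the orders of the vertex stabilizers. Replace each vertex of $\B[I]$ by $N$ copies, and each face by all of its lifts. The action of $\Lambda$ lifts to a free action on the resulting complex $\B'$. This complex is simply connected: the copies of a vertex have the same connected link, so any loop can be pushed into one copy of $\B[I]$. The local spectral bounds are unchanged.

We check that a vertex link $L'$ of $\B'$, lying over a link $L$, is an $\Omega(\beta)$-coboundary expander. Let $U$ be a cochain on $L'$ of defect $\eps$. Let $xyz$ be a random triangle of $L$, with random lifts $x',y',z'$. By averaging, we can fix a lift $\hat x$ of each vertex $x$ so that all eight ways of mixing the fixed and the random lifts have defect $O(\eps)$. Then, with errors $O(\eps/\beta)$,
\[
U_{\hat x\hat y}\approx g_xg_y^*,\qquad U_{x'\hat y}\,g_y\approx U_{x'\hat z}\,g_z
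\]
for some unitaries $g_x$. By (E2), the last two expressions are close to a unitary $g_{x'}$. Hence $U_{x'y'}\approx U_{x'\hat z}U_{\hat zy'}\approx g_{x'}g_{y'}^*$, as required.

Theorem \ref{t:main} therefore applies to $\Lambda\backslash\B'$, whose fundamental group is $\Lambda$. The passage to the group is as in \cite{CL1}. Fix a spanning tree, and present $\Lambda$ by the remaining edges and the triangles. An approximate representation is a cochain equal to $1$ on the tree. A nearby cocycle is close to $1$ on the tree, so a small change of gauge turns it into a homomorphism. Changing the finite presentation affects only the constant. \qed

\paragraph{Proof of Corollary \ref{c:del}.}
The extension $\widetilde\Gamma$ acts properly and cocompactly on the building, and it preserves colors because $\mathrm{Sp}_{2g}$ is simply connected. So it is linearly flexibly stable in $\U$. Suppose that it is hyperlinear, and let $z\ne1$. There are approximate representations whose normalized defects tend to zero, and which keep $z$ away from the identity. By stability, $z$ survives in a finite dimensional unitary representation. Finitely generated linear groups are residually finite, so $z$ survives in a finite quotient. Thus $\widetilde\Gamma$ is residually finite, a contradiction. Finally, sofic groups are hyperlinear. \qed

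\end{document}
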